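# Minimal volume is controlled by the scale-invariant curvature integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian $n$-manifold satisfies $\operatorname{MinVol}(M)\le C_n\int_M|\mathrm{Rm}|^{n/2}$, with no further hypothesis. Consequently, small $L^{n/2}$ curvature forces an F-structure of positive rank in every dimension, and Gromov's gap question for $\inf\int|\mathrm{Rm}|^2$ has a positive answer in dimension four. Also, the minimal volume of an Einstein four-manifold is comparable to its Euler characteristic, as conjectured by Song. The method further gives diffeomorphism finiteness under an $L^{n/2}$ curvature bound with no Ricci bound, and a version of the Chau–Martens theorem with no Sobolev inequality and no pointwise curvature bound.

## 1. Introduction

Throughout, manifolds are connected and without boundary, $n\ge3$, $p=n/2$, and
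$$E(g)=\int_M|\mathrm{Rm}_g|^{p}\,dV_g .$$

Chau and Martens [CM] proved that a complete manifold of bounded curvature has an immortal Ricci flow if $E$ is small relative to the Sobolev constant. They deduced that the manifold is diffeomorphic to $\mathbb R^n$, under an integrability condition later removed in [HP]. Behind this work lies a broader question: how much of the Cheeger–Gromov theory of bounded curvature survives when only $E$ is controlled?

For closed $M$, put
$$I(M)=\inf_gE(g),\qquad \operatorname{MinVol}(M)=\inf\{\operatorname{vol}(M,g):|\sec_g|\le1\}.$$
Trivially $I(M)\le C_n\operatorname{MinVol}(M)$. Our main result is the converse.

**Theorem A.** *There is $C_n$ such that every closed Riemannian $n$-manifold satisfies*
$$\operatorname{MinVol}(M)\le C_n\int_M|\mathrm{Rm}_g|^{n/2}\,dV_g .$$

The exponent is optimal. For $q<n/2$, every $M$ has a unit-volume metric with $\int|\mathrm{Rm}|^q\le C(n,q)$: glue a tiny copy of $M$ into a round sphere.

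**Corollary 1.** *There is $\varepsilon_n>0$ such that a closed $n$-manifold with $I(M)<\varepsilon_n$ has an F-structure of positive rank. If $n=4$, then moreover $I(M)=\operatorname{MinVol}(M)=0$.*

*Proof.* A closed manifold with $|\sec|\le1$ and sufficiently small volume has an F-structure of positive rank [CG]. In dimension four it has zero minimal volume [R]. ∎

Gromov asked whether the values of $I$ have a gap at zero; see [An, §4]. Anderson [An, Theorem 4.18] gave a partial answer for $n=4$ by producing an F-structure. Corollary 1 answers the question for $n=4$ and produces the F-structure in all dimensions. For $n\ge5$ we do not prove the gap, but Theorem A shows that it is equivalent to Gromov's gap conjecture for minimal volume.

**Corollary 2.** *There is a universal $C$ such that every closed four-manifold admitting an Einstein metric satisfies $C^{-1}\chi(M)\le\operatorname{MinVol}(M)\le C\chi(M)$.*

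*Proof.* By Chern–Gauss–Bonnet, $E(g)\ge32\pi^2\chi(M)$ for every $g$, with equality for Einstein metrics. ∎

Song [So] proved these bounds for the smaller *essential* minimal volume and conjectured them for the minimal volume.

**Theorem B.** *Given $n$ and $E_0,V_0,v>0$, only finitely many diffeomorphism types of closed $n$-manifolds admit a metric with*
$$E(g)\le E_0,\qquad \operatorname{vol}(M)\le V_0,\qquad \operatorname{vol}B(x,r)\ge vr^n\quad(x\in M,\ r\le1).$$

Anderson and Cheeger [AC] proved finiteness under a two-sided Ricci bound, and Jiang and Wei [JW] under a lower Ricci bound. Streets [St] treated $n=4$ with $E_0$ small. Lee and Lee [LL] asked whether the Ricci assumption in [JW] can be removed. Theorem B removes it.

**Theorem C.** *There is $\varepsilon_n>0$ with the following property. Let $(M^n,g)$ be complete, and suppose that for some $v>0$,*
$$\operatorname{vol}B(x,r)\ge vr^n\quad(x\in M,\ r>0),\qquad E(g)\le\varepsilon_nv .$$
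*Then $g$ is the initial metric of a complete Ricci flow on $[0,\infty)$ with $|\mathrm{Rm}|\le1/t$, and $M$ is diffeomorphic to $\mathbb R^n$.*

A Sobolev inequality with constant $C_g$ gives $v=c_nC_g^{-n/2}$ [Ca]. So Theorem C contains the existence and diffeomorphism statements of [CM], up to the dimensional constant. For unbounded curvature, the best previous result [LL], which improves [CHL, Ma], assumes both a Sobolev inequality and an upper bound on volume ratios.

**Method.** The cited Ricci flow arguments absorb the reaction term $|\mathrm{Rm}|^{p+1}$ using a Sobolev inequality. We use instead that
$$\int|\mathrm{Rm}|^p\,(1-\Lambda t|\mathrm{Rm}|)\,dV$$
is nonincreasing while $t|\mathrm{Rm}|$ is small, however collapsed the manifold is. In §3 we freeze the flow wherever $t|\mathrm{Rm}|$ ceases to be small, and charge each frozen ball to its own energy. In §4 a divergence identity shows that the resulting manifold has controlled size outside almost conical necks, which we then shorten. Theorems B and C are proved in §5.

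The cut-off flow is Yang's local Ricci flow [Y]. Iteration on shrinking domains follows Hochard [Ho] and Simon–Topping. The division into bodies and necks goes back to [AC].

## 2. Standard facts

The constants $C,c>0$ depend only on $n$ unless indicated otherwise.

**Lifts.** Suppose $|\nabla^i\mathrm{Rm}|\le\epsilon$ on $B(x,4)$ for $i\le m$, where $m\le50$ and $\epsilon$ is small. Then $\exp_x$ is a local diffeomorphism on $B_4\subset T_xM$, and $\exp_x^*g$ is $C\epsilon$-close to the Euclidean metric in $C^m$. For every measure $\mu\ge0$,
$$(\exp_x^*\mu)(B_1)\le C\,\frac{\mu(B(x,1))}{\operatorname{vol}B(x,1)}.\tag{2.1}$$
Indeed, let $y,y'\in B(x,1)$. Lifting a path of length less than $2$ injects the preimages of $y$ in $B_1$ into the preimages of $y'$ in $B_3$, as in [CGT]. Integrating over $y'$ shows that $y$ has at most $C/\operatorname{vol}B(x,1)$ preimages in $B_1$.

**Mollification** (cf. [GW]). Fix a radial $\xi\in C_c^\infty(B_1)$ with $\int\xi=1$ and $\int|w|^2\xi(w)\,dw=0$. For Lipschitz $u$ and $0<s\le1$, put
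$$u_s(x)=\int_{T_xM}u(\exp_x(sw))\,\xi(w)\,dw .$$
In Euclidean space this fixes quadratic polynomials. Under the curvature hypothesis above, $u_s$ is smooth near $x$, and at $x$,
$$|u_s-u|\le Cs\operatorname{Lip}u,\qquad|\nabla^iu_s|\le Cs^{1-i}\operatorname{Lip}u\quad(1\le i\le m-3).\tag{2.2}$$
To see this, work in the lift, take $\exp_x(sw)$ as the integration variable, and differentiate the kernel. The same applies when $s$ is a smooth function with $|\nabla^is|\le Cs^{1-i}$.

**Interpolation.** Taylor's formula along geodesics gives, for any tensor $T$,
$$|\nabla T|(x)\le C\Big(s^{-1}\sup_{B(x,s)}|T|+s\sup_{B(x,s)}|\nabla^2T|\Big).\tag{2.3}$$

None of these facts requires an injectivity radius bound.

## 3. Ricci flow with freezing

### 3.1. One step

Put $\Phi_t(\zeta)=\zeta^p(1-\Lambda t\zeta)$, where $\Lambda=\Lambda(n)$ is chosen below. Since $p\ge3/2$, when $\Lambda t\zeta$ is small we have
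$$\tfrac12\zeta^p\le\Phi_t\le\zeta^p,\qquad \zeta^{p-1}\le\Phi_t'\le p\zeta^{p-1},\qquad\Phi_t''\ge\tfrac12\zeta^{p-2}.\tag{3.1}$$
The density $\Phi_t(|\mathrm{Rm}|)\,dV$ is invariant under parabolic rescaling.

**Lemma 3.1.** *There are dimensional constants $A\ge20$, $\Lambda$ and $\delta_0$ with the following property. Let $(M,\bar g)$ be complete and let $\Omega$ be precompact and open. Suppose $|\nabla^i\mathrm{Rm}|\le\delta\le\delta_0$ on $\Omega$ for $i\le50$. Put $d=\operatorname{dist}_{\bar g}(\cdot,M\setminus\Omega)$, with $d=\infty$ if $\Omega=M$. Then there is a smooth family $g(t)$, $1\le t\le4$, with $g(1)=\bar g$, such that:*

*(a) $\partial_tg=-2a\,\mathrm{Ric}$, where $0\le a\le1$, $a=0$ on $\{d\le4\}$, and $a=1$ on $\{d>A\}$.*

*(b) $|\nabla^i\mathrm{Rm}|\le C\delta$ on $\Omega$ for $i\le30$. At $t=4$, $|\nabla^i\mathrm{Rm}|\le C$ on $\{d>A\}$ for $i\le51$.*

*(c) With $\mathcal E=\int_\Omega\Phi_1(|\mathrm{Rm}_{\bar g}|)\,dV_{\bar g}$,*
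$$\int_{\{d>A\}}\Phi_4(|\mathrm{Rm}|)\,dV_{g(4)}\le\mathcal E,\qquad\int_{\{a>0\}}|\mathrm{Rm}|^p\,dV_{g(t)}\le C\mathcal E .$$

The constant $1$ in the first inequality of (c) is what permits arbitrarily many steps.

*Proof.* Embedding a neighbourhood of $\overline\Omega$ isometrically in a closed manifold, we may assume that $M$ is closed.

*Cutoff.* Mollify $\min(d,A+10)$ at a small dimensional scale. This gives a smooth $u$ on $\{d>4\}$ with $|u-\min(d,A+10)|\le1$ and $|\bar\nabla^iu|\le C$ for $1\le i\le47$. These bounds are independent of $A$.

Let $G=\{d>4,\ u>6\}$. Let $\varphi\in[0,1]$ be a fixed smooth function of $u$, equal to $0$ for $u\le7$ and to $1$ for $u\ge8$, extended by zero. Then $\varphi$ has compact support in $G$, equals $1$ on $\{d>9\}$, and has derivatives supported in $T=\{7\le u\le8\}$.

*Existence.* Let $X^l=\varphi^2g^{ab}(\Gamma^l_{ab}-\bar\Gamma^l_{ab})$. We solve
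$$\partial_tg=-2\varphi^2\mathrm{Ric}+\mathcal L_Xg,\qquad g(1)=\bar g.\tag{3.2}$$
Write $k=g-\bar g$. Add $\epsilon\bar\Delta k$ to the right side, with $\epsilon$ so small that $\epsilon|\bar\nabla^i\overline{\mathrm{Rm}}|\le1$ on all of $M$ for $i\le50$. By the Ricci–DeTurck formula [Sh, Lemma 2.1], the equation becomes the strictly parabolic system
$$\Box k=\varphi^2\big(g*\overline{\mathrm{Rm}}+\bar\nabla k*\bar\nabla k\big)+\varphi\,\bar\nabla\varphi*\bar\nabla k,$$
where $\Box=\partial_t-(\varphi^2g^{ab}+\epsilon\bar g^{ab})\bar\nabla_a\bar\nabla_b$, and the contractions $*$ have coefficients smooth in $k$.

Let $\mathcal N=\sum_{j\le40}|\bar\nabla^jk|^2$. While $\mathcal N\le1/4$, differentiation gives, for $j\le40$,
$$|\Box\bar\nabla^jk|\le C\varphi|\bar\nabla^{j+1}k|+C\mathcal N^{1/2}+C\delta,$$
because every term containing $\bar\nabla^{j+1}k$ retains a factor $\varphi$. Hence
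$$\Box\mathcal N\le\sum_{j\le40}\big(-\varphi^2|\bar\nabla^{j+1}k|^2+2|\bar\nabla^jk|\,|\Box\bar\nabla^jk|\big)\le C\mathcal N+C\delta^2 .$$
For small $\delta_0$, the maximum principle gives $\mathcal N\le C\delta^2$ for $t\le4$. For $j>40$ we have, inductively,
$$|\Box\bar\nabla^jk|\le C_j\big(\varphi|\bar\nabla^{j+1}k|+|\bar\nabla^jk|+1\big),$$
where $C_j$ depends on $\bar g$ and $\varphi$ but not on $\epsilon$. The same argument therefore bounds all derivatives independently of $\epsilon$.

So the solutions exist on $[1,4]$ and subconverge smoothly, as $\epsilon\to0$, to a solution of (3.2). It equals $\bar g$ off $\operatorname{supp}\varphi$ and satisfies $\mathcal N\le C\delta^2$. In particular $|X|\le C\delta$, and $|\nabla^i\mathrm{Rm}|\le C\delta$ on $\Omega$ for $i\le30$. The first two $g(t)$-derivatives of $u$ and $\varphi$ are bounded by $C$.

*Energy.* Put $D_t=\partial_t-\mathcal L_X$. Since $D_tg=-2\varphi^2\mathrm{Ric}$,
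$$D_t\mathrm{Rm}=\varphi^2(\Delta\mathrm{Rm}+\mathrm{Rm}*\mathrm{Rm})+\nabla\varphi^2*\nabla\mathrm{Rm}+\nabla^2\varphi^2*\mathrm{Rm}.$$
For $0<\epsilon\le\delta$, let $\zeta=(|\mathrm{Rm}|^2+\epsilon^2)^{1/2}$. Then $|\nabla\zeta|\le|\nabla\mathrm{Rm}|$, and on $G$,
$$D_t\zeta\le\varphi^2\Delta\zeta-\varphi^2\frac{|\nabla\mathrm{Rm}|^2-|\nabla\zeta|^2}{\zeta}+C\zeta^2+C1_T\big(\varphi|\nabla\mathrm{Rm}|+\zeta\big).$$
Let $e=\Phi_t(\zeta)$. When (3.1) holds, the chain rule gives
$$D_te\le\varphi^2\Delta e-\tfrac12\varphi^2\zeta^{p-2}|\nabla\mathrm{Rm}|^2+(C-\Lambda)\zeta^{p+1}+C1_T\big(\varphi\zeta^{p-1}|\nabla\mathrm{Rm}|+\zeta^p\big),$$
with $C$ independent of $\Lambda$. Also $D_t\,dV=-\varphi^2\operatorname{scal}\,dV\le C\zeta\,dV$. Choose $\Lambda$ large, and then $\delta_0$ so small that (3.1) applies. By Young's inequality,
$$D_t(e\,dV)\le(\varphi^2\Delta e+C1_Te)\,dV.\tag{3.3}$$

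Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\beta(s)=c\int_{-\infty}^s\exp(s')\vartheta(s')\,ds'$, normalized so that $\beta=1$ on $[1,\infty)$. Then $0<\beta\le1$, $\beta'\ge0$ and $\beta''\le\beta'$, and $\beta'=\beta$ on $(-\infty,0]$.

Let $\omega=\beta(u-8-Qt)$ with $Q>0$. On $T$ we have $\beta=\beta'$. Therefore
$$\Delta(\varphi^2\omega)+C1_T\omega\le C'\beta',\qquad D_t\omega\le(C'-Q)\beta',$$
with $C'$ dimensional. Take $Q=2C'$. Since $\varphi$ and $X$ have compact support in $G$, (3.3) gives
$$\frac d{dt}\int_G\omega e\,dV\le\int_Ge\,\big(D_t\omega+\Delta(\varphi^2\omega)+C1_T\omega\big)\,dV\le0.\tag{3.4}$$
Integrate in time and let $\epsilon\to0$. Set $A=4Q+20$. Then $c\le\omega\le1$ on $G$, and $\omega(\cdot,4)=1$ on $\{d>A-1\}$.

*Gauge.* Pull back by the flow of $-X$. This flow is supported in $\operatorname{supp}\varphi$ and moves points by less than $1$. We obtain (a), with $a=1$ on $\{d>10\}$, and the first part of (b). Part (c) follows from (3.4). Shi's local derivative estimates on $\{d>10\}$ give the second part of (b). ∎

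### 3.2. The iteration

Let $(M,g)$ be complete with $E=E(g)<\infty$. Fix a precompact open set $\Omega_0$, a radius $R>0$, and a small $\delta$. Write
$$[g]_r=\max_{i\le50}r^{2+i}|\nabla^i\mathrm{Rm}_g| .$$
Put $r_j=2^{j-J}R$ and $t_j=r_j^2$, with $J\ge2$ so large that $[g]_{r_0}\le\delta$ on $\Omega_0$. Set $g(t)=g$ for $0\le t\le t_0$. We write $g_j=g(t_j)$, and $B_j$, $\operatorname{vol}_j$ for its balls and volume.

Suppose $j<J$ and $[g_j]_{r_j}\le\delta$ on $\Omega_j$. Apply Lemma 3.1 to $(r_j^{-2}g_j,\Omega_j)$ and rescale, extending $g(t)$ to $[t_j,t_{j+1}]$. Put
$$d_j=\operatorname{dist}_{g_j}(\cdot,M\setminus\Omega_j),\qquad U_j=\{d_j>Ar_j\},\qquad U_j'=\{d_j>(A+20)r_j\}.$$
Let
$$Z_{j+1}=\{x\in U_j':[g_{j+1}]_{r_{j+1}}(x)>\delta\}\quad\text{if }j+1<J,\qquad Z_J=U'_{J-1}.$$
Choose a maximal $2r_{j+1}$-separated subset $P_{j+1}\subset Z_{j+1}$ with respect to $g_{j+1}$, and define
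$$\Omega_{j+1}=U_j'\setminus\bigcup_{z\in P_{j+1}}\overline B_{j+1}(z,2r_{j+1}).$$
This set misses $Z_{j+1}$, so the construction continues until $\Omega_J=\emptyset$.

For $t\ge t_j$, the metric is stationary on a neighbourhood of $M\setminus\Omega_j$. Everywhere $|\partial_tg|\le C\delta/t$, so for small $\delta$,
$$(s/t)^{1/(8n)}g(t)\le g(s)\le(t/s)^{1/(8n)}g(t)\qquad(0<s\le t).\tag{3.5}$$

Call $(x,t)$ *active* if $x\in U_j'$ and $t_j\le t\le t_{j+1}$ for some $j<J$. For such a pair, $B_{g(t)}(x,4\sqrt t)\subset U_j$, and on this ball
$$a=1,\qquad t|\mathrm{Rm}|+t^{3/2}|\nabla\mathrm{Rm}|\le C\delta\le1.\tag{3.6}$$

**Lemma 3.2.** *We have*
$$\sum_{0<j<J}\ \sum_{z\in P_j}r_j^{-n}\operatorname{vol}_jB_j(z,r_j)\le C(n,\delta)E.\tag{3.7}$$
*Moreover $\int_{\{a>0\}}|\mathrm{Rm}|^p\,dV_{g(t)}\le CE$, and every precompact open set $U$ satisfies*
$$\big|\operatorname{vol}_{g(t)}(U)^{2/n}-\operatorname{vol}_g(U)^{2/n}\big|\le CE^{2/n}t.\tag{3.8}$$

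*Proof.* Let $\mathcal E_j=\int_{\Omega_j}\Phi_{t_j}(|\mathrm{Rm}|)\,dV_{g_j}$, so that $\mathcal E_0\le E$. The balls $B_j(z,r_j)$, $z\in P_j$, and the set $\Omega_j$ are disjoint subsets of $U_{j-1}$. Lemma 3.1(c) gives
$$\mathcal E_j+\tfrac12\sum_{z\in P_j}\int_{B_j(z,r_j)}|\mathrm{Rm}|^p\,dV_{g_j}\le\mathcal E_{j-1}.$$
In particular $\mathcal E_j\le E$. The bound on $\{a>0\}$ now follows from Lemma 3.1(c). Then (3.8) follows from $\partial_t\,dV=-a\operatorname{scal}\,dV$ and Hölder's inequality.

Let $z\in P_j$ with $j<J$, and rescale so that $r_j=1$. On $B_j(z,4)$ we have $|\nabla^i\mathrm{Rm}|\le C$ for $i\le51$, while $|\nabla^i\mathrm{Rm}|(z)>\delta$ for some $i\le50$. Applying (2.3) at most $50$ times gives a point of $B_j(z,1/2)$ where $|\mathrm{Rm}|\ge c(n,\delta)$. The gradient bound and Bishop–Gromov then give
$$\int_{B_j(z,1)}|\mathrm{Rm}|^p\,dV_{g_j}\ge c(n,\delta)\operatorname{vol}_jB_j(z,1).$$
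Summing proves (3.7). ∎

### 3.3. The resulting metric

A *marking* of a closed manifold $(M,h)$ is a nonempty finite family of points $z_\alpha$ and radii $r_\alpha>0$. Put
$$\rho(x)=\min_\alpha\big(r_\alpha^2+d_h(x,z_\alpha)^2\big)^{1/2},\qquad S=\sum_\alpha r_\alpha^{-n}\operatorname{vol}_hB_h(z_\alpha,r_\alpha).$$
The function $\rho$ is $1$-Lipschitz. The marking is *$\delta$-regular* if
$$|\nabla^i\mathrm{Rm}_h|\le\delta\rho^{-2-i}\quad\text{on }M\text{ for }i\le30 .$$

**Proposition 3.3.** *Let $M$ be closed and $\Omega_0=M$. The pairs $(z,r_j)$, with $z\in P_j$ and $1\le j\le J$, form a $C\delta$-regular marking of $h=g_J$, and*
$$S\le C(n,\delta)\big(E+R^{-n}\operatorname{vol}(M,g)\big).$$

*Proof.* The family is nonempty, since otherwise $\Omega_J=M$. For $z\in P_j$ we have $h=g_j$ on $\overline B_j(z,2r_j)$. So (3.7) bounds the terms of $S$ with $j<J$. The balls with $j=J$ are disjoint, so their terms total at most $R^{-n}\operatorname{vol}(M,h)$, which is bounded by (3.8).

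Let $L=2(A+20)$. We show by induction that
$$\rho\le Lr_j\quad\text{on }M\setminus\Omega_j.\tag{3.9}$$
This is vacuous for $j=0$. Let $x\notin\Omega_{j+1}$. If $x$ lies in a ball removed at that step, then $\rho(x)\le3r_{j+1}$. Otherwise $d_j(x)\le(A+20)r_j$. A shortest $g_j$-path from $x$ to $M\setminus\Omega_j$ then misses $U_j'$, so $h=g_{j+1}$ along it. Its $h$-length is at most $Lr_j$. Hence $\rho(x)\le2Lr_j=Lr_{j+1}$.

Near a point of $\Omega_j\setminus\Omega_{j+1}$ we have $h=g_{j+1}$. At that point, Lemma 3.1(b) and (3.9) give $|\nabla^i\mathrm{Rm}_h|\le C\delta r_j^{-2-i}\le C'\delta\rho^{-2-i}$. ∎

## 4. From a marking to bounded curvature

**Proposition 4.1.** *There is $\delta_1(n)>0$ with the following property. If a closed manifold $(M,h)$ has a $\delta$-regular marking with $\delta\le\delta_1$, then $M$ has a metric $g^*$ with*
$$|\mathrm{Rm}_{g^*}|\le C,\qquad\operatorname{vol}(M,g^*)\le CS.$$
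*If also $\operatorname{vol}_hB_h(x,\rho(x)/8)\ge\kappa\rho(x)^n$ for all $x$, then $\operatorname{vol}(M,g^*)\ge c\kappa$ and $\operatorname{diam}(M,g^*)\le CS/\kappa$.*

**Proof of Theorem A.** Apply Propositions 3.3 and 4.1 with a small dimensional $\delta$, and rescale $g^*$. This gives
$$\operatorname{MinVol}(M)\le C\big(E(g)+R^{-n}\operatorname{vol}(M,g)\big).$$
Let $R\to\infty$. ∎

The rest of this section proves Proposition 4.1. Derivatives refer to $h$. The symbol $\Psi(\epsilon)$ denotes a nonnegative quantity that depends only on $n$ and $\epsilon$ and tends to $0$ with $\epsilon$.

Let $\hat d$, $\hat B$ and $\hat V$ be the distance, balls and volume of the continuous metric $\rho^{-2}h$. To smooth this metric, mollify $\max\{0,1-|\log_2\rho-j|\}$ at scale $c2^j$, multiply by $2^j$, and sum over $j\in\mathbb Z$. For small $c$, (2.2) shows that the result $\tilde\rho$ satisfies
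$$\rho/4\le\tilde\rho\le4\rho,\qquad|\nabla^i\tilde\rho|\le C\rho^{1-i}\quad(i\le27).$$
Thus $\tilde h=\tilde\rho^{-2}h$ has curvature bounded by $C$. By Bishop–Gromov, $\hat V$ is uniformly doubling on $\hat d$-balls of bounded radius.

### 4.1. A divergence identity

Put $f=\rho^2/2$. Suppose $\alpha$ realizes the minimum defining $\rho(x)$, and let $\gamma:[0,\ell]\to M$ be a minimizing geodesic from $z_\alpha$ to $x$. Then
$$\rho(\gamma(s))\ge\rho(x)-(\ell-s)\ge s,$$
so $|\sec|\le\delta/s^2$ at $\gamma(s)$. Apply the second variation of energy to the fields $(s/\ell)w(s)$, with $w$ parallel. This gives a smooth upper barrier for $f$ at $x$ with Hessian at most $(1+\delta)h$. If $\ell=0$, such a barrier is immediate. Hence $f$ is semiconcave and
$$\nabla^2f\le(1+\delta)h\tag{4.1}$$
in the sense of distributions. Where $f$ is differentiable, $q:=2f-|\nabla f|^2=r_\alpha^2$.

Regard $\Delta f$ as a measure, and define the scale-invariant measures
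$$\mu=\rho^{-n}\big(n(1+\delta)\,dV-\Delta f\big)+q\rho^{-2}\hat V\ \ge0,\qquad\nu=\mu-n\delta\hat V.$$
Since $|\nabla f|^2=\rho^2-q$, the product rule gives
$$\nu=-\operatorname{div}(\rho^{-n}\nabla f)+(n+1)q\rho^{-2}\hat V.\tag{4.2}$$

**Lemma 4.2.** $\nu(M)\le CS$.

*Proof.* By (4.2), it suffices to bound $\int q\rho^{-n-2}\,dV$. Fix $\alpha$, write $r=r_\alpha$, and use polar coordinates at $z_\alpha$. Along a given ray, let $\ell$ be the supremum of the distances, before the cut point, at which $\alpha$ realizes the minimum.

The same second variation gives $\Delta d(\cdot,z_\alpha)\le(n-1)(1+\delta)/s\le n/s$ for $s<\ell$. So the polar Jacobian $\mathcal J$ has $\mathcal J(s)/s^n$ nonincreasing on $(0,\ell)$. For $s>r$, compare $\mathcal J(s)$ with its values on $[r/2,r]$. This yields
$$\int_0^\ell\frac{r^2\,\mathcal J(s)\,ds}{(r^2+s^2)^{1+n/2}}\le Cr^{-n}\int_0^{\min(r,\ell)}\mathcal J(s)\,ds .$$
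Integrate over directions and sum over $\alpha$. ∎

### 4.2. Small $\mu$ forces a cone

Let $F(x)=f_{\tilde\rho(x)/400}(x)$, a smooth function. Define the continuous function
$$D=\rho^{-2}\Big(|2F-\rho^2|+\big||\nabla F|^2-\rho^2\big|\Big)+\sum_{i\le15}\rho^i\,\big|\nabla^i(\nabla^2F-h)\big| .$$

**Lemma 4.3.** *For every $\epsilon>0$ there is $\eta=\eta(n,\epsilon)>0$ with the following property. Suppose $\delta\le\eta$ and $\mu(\hat B(x,10))\le\eta\hat V(\hat B(x,10))$. Then on $\hat B(x,9)$ we have $D<\epsilon$, and $|\nabla f-\nabla F|<\epsilon\rho$ wherever $f$ is differentiable.*

*Proof.* Take a sequence with $\eta\to0$ for which the conclusion fails at a point $x'\in\hat B(x,9)$. Rescale so that $\rho(x')=1$. We have $\hat B(x',1/9)\subset B_h(x',1/8)\subset\hat B(x,10)$. By doubling and (2.1), the lift of $\mu$ to $B_{1/8}\subset T_{x'}M$ has mass tending to zero.

The lifted metrics converge to the Euclidean metric in $C^{30}$. After passing to a subsequence, the lifts of $f$ converge uniformly to a function $f_\infty$. By (4.1), $\partial^2f_\infty\le\mathrm{Id}$. The first term of $\mu$ tends to zero, so $\Delta f_\infty=n$. Hence $\partial^2f_\infty=\mathrm{Id}$.

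By semiconcavity, the gradients converge locally uniformly on the sets where they exist. The second term of $\mu$ then gives $|\nabla f_\infty|^2=2f_\infty$. Thus $f_\infty(y)=\frac12|y-y_0|^2$ for some $y_0$.

Near $0$, the lifts of $F$ are bounded in $C^{27}$. They converge uniformly to $f_\infty$, because Euclidean mollification at any scale fixes quadratics. So they converge in $C^{20}$. Therefore $D(x')\to0$, and $|\nabla f-\nabla F|(x')\to0$ when this is defined. This is a contradiction. ∎

### 4.3. Necks

We need a uniform form of the rigidity of spherical space forms.

**Lemma 4.4.** *Let $\sigma$ be a metric on a closed manifold $\Sigma^{n-1}$ with $|\sec-1|\le\epsilon$ and $|\nabla^i\mathrm{Rm}|\le C$ for $i\le10$. For small $\epsilon$, there is a metric $\Pi(\sigma)$ of constant curvature $1$ with*
$$\|\Pi(\sigma)-\sigma\|_{C^2(\sigma)}\le\Psi(\epsilon).$$
*For a smooth path $\sigma_t$ of such metrics, there is a smooth isotopy $\psi_t$ with $\psi_0=\mathrm{id}$ and $\psi_t^*\Pi(\sigma_t)=\Pi(\sigma_0)$.*

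*Proof.* By Myers' theorem, Klingenberg's injectivity radius estimate and Cheeger–Gromov compactness, the universal cover $\tilde\Sigma$ is $\Psi(\epsilon)$-close in $C^9$ to the unit sphere. Its first $n$ nonzero eigenvalues are therefore close to $n-1$, and the next is close to $2n$.

Let $\phi=(\phi_1,\dots,\phi_n)$ be an $L^2$-orthonormal basis of the corresponding $n$-dimensional spectral subspace. By elliptic estimates, $\phi/|\phi|:\tilde\Sigma\to S^{n-1}$ is $C^3$-close to an isometry of the sphere. In particular it is a diffeomorphism. The pullback of the round metric does not depend on the basis. It is therefore invariant under deck transformations, and descends to a metric $\Pi(\sigma)$.

Along a path, the spectral gap lets us choose the bases smoothly. On $\tilde\Sigma$ we then have $\partial_t\Pi(\sigma_t)=\mathcal L_{Y_t}\Pi(\sigma_t)$ for smooth vector fields $Y_t$. Average $Y_t$ over the finite deck group, and let $\psi_t$ be the flow of its negative on $\Sigma$. ∎

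Fix a sufficiently small $\epsilon_0(n)$. On $\{D<\epsilon_0\}$ put
$$\tau=\tfrac12\log(2F),\qquad g^\circ=h/(2F),\qquad Y=\nabla\tau/|\nabla\tau|^2 .$$
Then $g^\circ=(1+O(D))\rho^{-2}h$ and $|d\tau|_{g^\circ}=1+O(D)$. The first ten $g^\circ$-derivatives of $Y$ and of $2F/\tilde\rho^2$ are bounded by $C$.

The level sets of $F$ have second fundamental form $\nabla^2F/|\nabla F|$ in $h$. By the Gauss equation, the metrics induced on them by $g^\circ$ have sectional curvature $1+O(D+\delta)$, with ten bounded derivatives of curvature.

A *section* is a closed connected hypersurface in $\{D<\epsilon_0\}$ on which $F$ is constant. Let $N$ be the union of all sections, and let $Z=M\setminus N$. The set $Z$ is nonempty, since it contains the critical points of $F$.

Sections that meet coincide, and for short times the flow of $Y$ takes a section to sections. So $N$ is open, and each component is a product $\Sigma\times(a,b)$ with second coordinate $\tau$ and $Y=\partial_\tau$. We record three properties.

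**(N1)** *If $D<\epsilon_0$ on $\hat B(x,9)$, then $x\in N$. Every section has $\hat d$-diameter at most $4$.*

Indeed, in the level set through $x$, the closed intrinsic $g^\circ$-ball of radius $5$ is compact. By Bonnet–Myers it is the whole component. Bonnet–Myers also gives the diameter bound.

**(N2)** *For $x\in\Sigma\times\{t\}$,*
$$\tfrac12\min(t-a,b-t)\le\hat d(x,Z)\le2\min(t-a,b-t).$$

The lower bound holds because $|d\tau|\le2$ in $\rho^{-2}h$. For the upper bound, follow the flow line through $x$. It has speed at most $2$, and its limit points at $\tau=a,b$ lie in $Z$.

**(N3)** *Put $\theta=\operatorname{vol}(S^{n-1})/|\pi_1\Sigma|$. The measure $\tau_*\hat V$ on $(a,b)$ has density between $\theta/2$ and $2\theta$. At a section where $D\le\epsilon$, its density differs from $\theta$ by at most $\Psi(\epsilon+\delta)\theta$.*

This follows from the coarea formula and Lemma 4.4.

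In each component with $b-a>200$, choose a *core* $K=\Sigma\times(a',b')$ with
$$a'=a+30,\qquad b-70<b'\le b-30,\qquad b'-a'\in40\mathbb N,$$
and write $\theta_K$ for its value of $\theta$. There are finitely many cores, since the corresponding components contain disjoint $\hat d$-balls of radius $10$. Let $M_0$ be the complement of the cores.

**Lemma 4.5.** *If $\delta$ is small, then $\hat V(M_0)+\sum_K\theta_K\le CS$.*

*Proof.* The collars $\Sigma\times(a,a+30)$ are disjoint subsets of $M_0$. By (N3),
$$\sum_K\theta_K\le C\hat V(M_0).\tag{4.3}$$

*The body $M_0$.* Let $\eta_0=\eta(n,\epsilon_0)$ and assume $\delta\le\eta_0$. By Lemma 4.3 and (N1), every $z\in Z$ satisfies
$$\mu(\hat B(z,10))>\eta_0\hat V(\hat B(z,10)).$$
Take a maximal $20$-separated subset of $Z$. By (N2), the balls of radius $10$ about its points are disjoint subsets of $M_0$, and the balls of radius $221$ cover $M_0$. Doubling gives
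$$\mu(M_0)\ge c_0\hat V(M_0),\tag{4.4}$$
where $c_0=c_0(n)$ is independent of $\delta$.

*The cores.* We claim that, whatever the length of $K$,
$$\nu(K)\ge-\Psi(\delta)\theta_K.\tag{4.5}$$
Divide $K$ into open blocks $\Sigma\times(t-20,t+20)$. The dividing sections have nonnegative $\nu$-measure. If every block has nonnegative $\nu$-measure, we are done.

Otherwise let $t_-\le t_+$ be the midpoints of the first and last blocks of negative $\nu$-measure. For $x\in\Sigma\times\{t_\pm\}$, the ball $\hat B(x,10)$ lies in the corresponding block, and $\hat B(x,9)$ contains the slab $\Sigma\times[t_\pm-1,t_\pm+1]$. So
$$\mu(\hat B(x,10))<n\delta\,\hat V(\text{block})\le C\delta\,\hat V(\hat B(x,10)).$$
By Lemma 4.3, almost everywhere on these two slabs,
$$D\le\Psi(\delta),\qquad|\langle\nabla\tau,\nabla f\rangle-1|\le\Psi(\delta).$$

Let $\phi(\tau)$ be a smooth function that increases from $0$ to $1$ on $[t_--1,t_-]$, equals $1$ on $[t_-,t_+]$, and decreases to $0$ on $[t_+,t_++1]$. By (4.2) and (N3),
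$$\int_K\phi\,d\nu\ge\int_K\phi'(\tau)\,\langle\nabla\tau,\nabla f\rangle\,d\hat V\ge(1-\Psi(\delta))\theta_K-(1+\Psi(\delta))\theta_K .$$
The function $1-\phi$ vanishes between the two chosen blocks. It equals $1$ on the blocks beyond them, which have nonnegative measure. On the chosen blocks we use $\nu\ge-n\delta\hat V$. Thus $\int_K(1-\phi)\,d\nu\ge-C\delta\theta_K$, which proves (4.5).

Combining Lemma 4.2 with (4.3)–(4.5) gives
$$CS\ge\nu(M_0)+\sum_K\nu(K)\ge\big(c_0-n\delta-\Psi(\delta)\big)\hat V(M_0).$$
For small $\delta$, the coefficient is at least $c_0/2$. ∎

### 4.4. Shortening the necks

Let $K=\Sigma\times(a',b')$ be a core, and let $\sigma_t$ be the metric induced by $g^\circ$ on $\Sigma\times\{t\}$. Lemma 4.4 gives an isotopy with $\psi_{a'}=\mathrm{id}$ and $\psi_t^*\Pi(\sigma_t)=\Pi(\sigma_{a'})$.

Choose a smooth map $m:[a',b']\to[a',b']$ equal to $a'$ on $[a',a'+3]$ and to $b'$ on $[b'-3,b']$. Choose a smooth $w>0$ equal to $1$ on these two intervals, with $\int_{a'}^{b'}w\le7$. Define
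$$\Theta(y,t)=(\psi_{m(t)}(y),t),\qquad g_K=\Theta_*\big(w(t)^2dt^2+\Pi(\sigma_{a'})\big).$$
Then $(K,g_K)$ is isometric to a round cylinder of length at most $7$ and volume at most $7\theta_K$. On the two end slabs, $g_K$ equals $d\tau^2+\Pi(\sigma_{a'})$ and $d\tau^2+\Pi(\sigma_{b'})$ respectively.

On each end slab, $\tilde h$ is uniformly equivalent to $g_K$ and has bounded first and second $g_K$-derivatives. To see this on the first slab, write $g^\circ=|Y|_{g^\circ}^2d\tau^2+\sigma_\tau$. The tensor $\partial_\tau\sigma_\tau$ is the restriction of $\mathcal L_Yg^\circ$, which is bounded together with its derivatives. Integration over an interval of length $3$ compares $g^\circ$ with $d\tau^2+\sigma_{a'}$ in $C^2$. Now use Lemma 4.4 and $\tilde h=(2F/\tilde\rho^2)g^\circ$. The second slab is identical.

Interpolate between $\tilde h$ and $g_K$ on $[a'+1,a'+2]$ and $[b'-2,b'-1]$ using fixed cutoffs of $\tau$. Use $g_K$ between these intervals and $\tilde h$ outside them. Doing this for every core gives a smooth metric $g^*$ on $M$ with $|\mathrm{Rm}|\le C$. By Lemma 4.5,
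$$\operatorname{vol}(M,g^*)\le C\hat V(M_0)+C\sum_K\theta_K\le CS .$$

Finally, every point is within $g^*$-distance $C$ of some $x\in M_0$, and $g^*=\tilde h$ on $B_h(x,\rho(x)/8)$. Under the additional hypothesis, every $g^*$-ball of a suitable dimensional radius therefore has volume at least $c\kappa$. Packing such balls along a minimizing geodesic bounds the diameter. This proves Proposition 4.1, and with it Theorem A. ∎

## 5. Noncollapsing

Return to the construction of §3.2, with $\delta$ a small dimensional constant. The next lemma plays the role that entropy monotonicity and the expanding balls lemma play in [CHL, Ma].

**Lemma 5.1.** *Suppose $\operatorname{vol}_gB_g(x,r)\ge vr^n$ for all $x$ and all $r\le R$, and suppose $E\le Hv$. Then every active pair satisfies*
$$\operatorname{vol}_{g(t)}B_{g(t)}(x,\sqrt t)\ge c(n,H)\,v\,t^{n/2}.$$

*Proof.* Let $\lambda v$ be the infimum of $t^{-n/2}\operatorname{vol}_{g(t)}B_{g(t)}(x,\sqrt t)$ over active pairs. It is positive by compactness, and we may assume that $\lambda$ is small. Choose an active pair $(x,t)$ with ratio at most $2\lambda v$. Rescale so that $t=1$; then $R\ge1$. Put
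$$U=B_{g(1)}(x,1),\qquad s_*=\lambda^4<1/4,\qquad\ell(s)=\operatorname{dist}_{g(s)}(x,M\setminus U).$$

By (3.5), $\operatorname{vol}_{g(s_*)}U\le2\lambda^{1/2}v$. By (3.8), $\operatorname{vol}_gU\le C(1+H)\lambda^{1/2}v$. For small $\lambda$ this is less than $v$, so $U$ does not contain $B_g(x,1)$. In particular $U\ne M$ and $\ell(1)=1$. The initial volume hypothesis and (3.5) give
$$\ell(0)\le C(n,H)\lambda^{1/(2n)},\qquad\ell(s)\ge s^{1/(16n)}\ge\sqrt s\quad(0<s\le1).\tag{5.1}$$

We now bound the growth of $\ell$ on $[0,s_*]$. It is constant for $s\le t_0$. For $t_0\le s\le s_*$, all pairs $(y,s)$ with $y\in\overline U$ are active. Indeed, if $(x,1)$ is active at step $j$, then $s<t_j$, and $\overline U\subset\Omega_j\subset U_i'$ for all $i<j$.

Let $\gamma\subset\overline U$ be a $g(s)$-geodesic realizing $\ell(s)$. Divide it into $k\le2\ell/\sqrt s$ arcs with lengths in $[\sqrt s/2,\sqrt s]$. Let $b_i\le1$ be the maximum of $s|\mathrm{Rm}|$ on the $i$th arc, attained at $y_i$. By (3.6), $s|\mathrm{Rm}|\ge b_i/2$ on $B_{g(s)}(y_i,b_i\sqrt s/2)$. Bishop–Gromov and the definition of $\lambda$ give
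$$\int_{B_{g(s)}(y_i,\sqrt s)}|\mathrm{Rm}|^p\,dV\ge c\lambda v\,b_i^{p+n}.$$
These balls have bounded overlap, because $\gamma$ is minimizing, and they lie in $\{a=1\}$. So Lemma 3.2 gives $\sum_ib_i^{p+n}\le CH/\lambda$.

Put $\theta=1/(p+n)$. By Hölder's inequality, for almost every $s$,
$$s\,\ell'(s)\le Cs\int_\gamma|\mathrm{Rm}|\le C\sqrt s\sum_ib_i\le C\ell^{1-\theta}\big(H\sqrt s/\lambda\big)^\theta .$$
Integration gives $\ell(s_*)^\theta\le\ell(0)^\theta+C(H\lambda)^\theta$. Together with (5.1), this yields
$$\lambda^{1/(4n)}\le C(n,H)\big(\lambda^{1/(2n)}+\lambda\big).$$
Hence $\lambda\ge c(n,H)$. ∎

**Proof of Theorem B.** Take $\Omega_0=M$ and $R=1$. Proposition 3.3 gives a marked metric $h$ with $S\le C(E_0+V_0)$.

Let $x\in\Omega_j\setminus\Omega_{j+1}$. If $j\ge1$, then $(x,t_j)$ is active. Lemma 5.1 and Bishop–Gromov give
$$\operatorname{vol}_jB_j(x,r)\ge c(n,E_0,v)\,r^n\qquad(r\le r_j).$$
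For $j=0$ this holds by hypothesis.

On $B_j(x,r_j)$ we have $h=g_{j+1}$. This is clear if $j+1=J$. Otherwise $d_{j+1}\le r_{j+1}$ on this ball, so the ball is unchanged by the next step and misses $\Omega_{j+2}$.

Take $r=\rho(x)/(2L)$, which is at most $r_j$ by (3.9). Then $B_j(x,r)\subset B_h(x,\rho(x)/8)$. So the additional hypothesis of Proposition 4.1 holds with $\kappa=\kappa(n,E_0,v)$.

Thus $g^*$ has curvature and diameter bounded above, and volume bounded below, in terms of $n,E_0,V_0,v$. Cheeger's finiteness theorem [Ch, P] completes the proof. ∎

**Proof of Theorem C.** Fix $x_0\in M$ and put $L'=A+21$. Run §3.2 with $\Omega_0=B_g(x_0,(L'+1)R)$.

Suppose $z\in P_j$ with $0<j<J$. Then $(z,t_j)$ is active. Lemma 5.1 with $H=1$, together with (3.7), gives $cv\le CE$. This is impossible if $\varepsilon_n$ is small. Hence $\Omega_{j+1}=U_j'$ whenever $j+1<J$.

We use the shrinking balls lemma [ST, Corollary 3.3]: if a Ricci flow satisfies $|\mathrm{Rm}|\le b/t$ on a precompact ball $B_{g(0)}(y,r)$, then
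$$B_{g(t)}(y,r-C\sqrt{bt})\subset B_{g(0)}(y,r).$$
We claim that for $y\in B_g(x_0,R)$,
$$B_j(y,L'(R-r_j))\subset\Omega_j\qquad(j<J).$$
This holds for $j=0$. If it holds for $j$ and $j+1<J$, then
$$B_j\big(y,L'(R-r_{j+1})+r_j\big)\subset U_j'=\Omega_{j+1}.$$
On this ball, $g(t)$ is a Ricci flow on $[t_j,t_{j+1}]$ with $|\mathrm{Rm}|\le C\delta/(t-t_j)$. Since $\delta$ is small, the shrinking balls lemma gives the claim for $j+1$.

Therefore $g(t_0+t)$, for $0\le t\le R^2/4-t_0$, is a Ricci flow on $B_g(x_0,R)$ starting at $g$. It satisfies $|\mathrm{Rm}|\le1/t$ and the volume bound of Lemma 5.1.

Let $R\to\infty$, choosing $J$ so that $t_0\to0$. The bound $1/t$, together with local bounds on the initial metric, gives uniform local curvature bounds up to $t=0$ [BC, Corollary 3.2]. Shi's local estimates then bound all derivatives. As in [CM, §5], a subsequence converges smoothly on compact sets to a Ricci flow on $M\times[0,\infty)$ starting at $g$. It is complete by the shrinking balls lemma.

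The curvature and volume bounds pass to the limit, so $\operatorname{inj}(g(t))\ge c(n,v)\sqrt t$ by [CGT]. By (3.5), $g(t)\le t^{1/(8n)}g(1)$ for $t\ge1$. Hence every compact set lies, for large $t$, in the ball $B_{g(t)}(x_0,c(n,v)\sqrt t)$, which is diffeomorphic to $\mathbb R^n$. By the Brown–Stallings theorem [Mi], a manifold in which every compact set lies in an open set diffeomorphic to $\mathbb R^n$ is itself diffeomorphic to $\mathbb R^n$. ∎
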